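\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bF}{\mathbf F}
\newcommand{\bs}{\mathbf s}
\newcommand{\hKr}{h_{\rm Kr}}
\newcommand{\hPa}{h_{\rm Pa}}
\newcommand{\mult}{\mathop{\rm mult}}
\newcommand{\pf}{\noindent{\it Proof:}\ }
\newtheorem{theo}{Theorem}[section]
\newtheorem{pr}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\title{Entropy of a random rewards schema and comparison of the Parry, Krengel and Poisson entropies}
\author{Claude}
\date{Autonomous unpublished manuscript}

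\begin{document}
\maketitle

\begin{abstract}
We compare the three classical notions of entropy for a conservative transformation preserving an infinite measure. Our main result is that Krengel's entropy never exceeds the entropy of the Poisson suspension. This answers a question of Janvresse, Meyerovitch, Roy and de la Rue. The suspension is viewed as a random rewards schema, and we show that superposing randomly delayed users destroys a bounded amount of entropy per reward, however many users there are. We deduce that positive Krengel entropy forces a Lebesgue component in the spectrum. We also construct a transformation with zero Parry entropy and positive Krengel entropy, which shows that these two notions differ.
\end{abstract}

\section{Introduction}
\subsection{Motivations}
The Kolmogorov--Sinai entropy has been extended in three ways to a conservative transformation $T$ preserving an infinite measure. Krengel \cite{Kr67} induces $T$ on sets of finite measure. Parry \cite{Pa69} measures the information lost at each step along a decreasing sequence of $\sigma$-fields. Roy \cite{Ro05} lets $T$ move a Poisson cloud of points and takes the entropy of the resulting probability preserving transformation $T_*$. We write $\hKr(T)$, $\hPa(T)$ and $h(T_*)$ for these quantities.

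Parry proved that $\hPa(T)\leq\hKr(T)$. Janvresse, Meyerovitch, Roy and de la Rue \cite{JMRR10} proved that $\hPa(T)\leq h(T_*)$. They also showed that the three entropies agree when $T$ is quasi-finite, that is, when the return time to some sweep-out set of finite measure has finite entropy. Not every transformation is quasi-finite \cite{AP09}, and Janvresse and de la Rue \cite{JR12} found one for which $0=\hKr(T)<h(T_*)$.

Two questions remain. The first, asked in \cite{JMRR10}, is whether some inequality between the Krengel and Poisson entropies holds in general. After \cite{JR12} the only candidate is $\hKr(T)\leq h(T_*)$, and to our knowledge it was not even known whether $h(T_*)=0$ implies $\hKr(T)=0$. The second is whether Parry's inequality is always an equality (see \cite{DS09,JMRR10}). We answer both.

We phrase the first question in the language of the random rewards schema of Cohen and Samorodnitsky \cite{CS06}, as treated by Dombry and Guillotin-Plantard \cite{DG09}. Many independent users collect rewards along their trajectories, and only the sum is observed. The idea of \cite{DG09} is to freeze the trajectories and to control the sum, uniformly in the number of users, by low moments of the occupation times of one user. There it is applied to characteristic functions, and similar moments appear in our entropy estimate. A Poisson suspension is such a schema: the users are the points of the cloud, and they earn a reward at each visit to a fixed set. We freeze the trajectories and leave only their starting times random. The sum then retains the entropy of the sequence of rewards, up to an error governed by the first two moments of the occupation times.

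The obstacle is that the sum does not tell which user earned which reward, and this information may cost an unbounded amount per reward. The usual remedy for sums of independent processes is to condition on the past of each summand (see for instance \cite{LMP99}). It leads to Parry's entropy, which we will see can be too small. We use instead the polynomial method introduced by Dvir \cite{Dv09} for Kakeya sets, with the multiplicities of \cite{DKSS13}, in a determinant form that goes back to Bombieri and Pila \cite{BP89}.

The results are stated below. Section 2 contains the entropy inequality for superpositions, Section 3 applies it to Poisson suspensions, and Section 4 separates the entropies of Parry and Krengel.

\subsection{Model and results}
Logarithms are natural and $H$ denotes Shannon entropy. Let $\cA$ be a finite alphabet, whose letters are the rewards. A {\it track} is a finite, possibly empty, sequence $((t_1,c_1),\dots,(t_k,c_k))$ in $\bbZ\times\cA$ with $t_1<\dots<t_k$. It describes a user who earns $c_j$ at time $t_j$, and its {\it word} is $c_1\cdots c_k$. A {\it team} is a sequence $F=(F_i)_{i\geq1}$ of tracks, all but finitely many of them empty. We denote by $W(F)$ the concatenation of the words of $F_1,F_2,\dots$, and by $K(F)$ its length. When the $i$-th user is delayed by $s_i$, the {\it superposition} of the team is the point measure
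$$Y(F,s)=\sum_{i\geq1}\ \sum_{(t,c)\in F_i}\delta_{(t+s_i,\,c)}.$$

\begin{theo}\label{theo1}
Let $F$ be a random team with $\bbE[K(F)^2]<\infty$ and let $\ell\geq1$ be an integer. Suppose that the delays $s_i$ are independent, uniform on $\{0,\dots,\ell-1\}$, and independent of $F$. Then
\begin{equation}\label{eq1.1}
H(Y(F,s))\ \geq\ H(W(F))-4\,\bbE[K(F)]-\frac3\ell\,\bbE[K(F)^2].
\end{equation}
\end{theo}

\noindent{\bf Remark:} The error does not involve the alphabet, the number of users or the waiting times between rewards, and these waiting times may depend on the rewards in any way. One cannot replace $W(F)$ by $F$. If each of $\ell$ users earns the same letter once, at independent uniform times in $\{0,\dots,\ell-1\}$, then $H(F)=\ell\log\ell$ whereas $H(Y(F,s))=O(\ell)$.

Now let $T$ be a conservative automorphism (an invertible measure preserving map) of a standard $\sigma$-finite measure space $(X,\cB,\mu)$. If $0<\mu(A)<\infty$, the first return map $T_A$ preserves the normalized restriction of $\mu$ to $A$. The entropies of Krengel and Parry are
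$$\hKr(T)=\sup_A\ \mu(A)\,h(T_A),\qquad \hPa(T)=\sup_{\cC}\ H_\mu(\cC\mid T^{-1}\cC).$$
The second supremum is over the sub-$\sigma$-fields $\cC$ on which $\mu$ is $\sigma$-finite and which satisfy $T^{-1}\cC\subset\cC$. About the conditional entropy $H_\mu$ we only need that it vanishes when the two $\sigma$-fields agree modulo $\mu$. When $T$ is ergodic, $\mu(A)h(T_A)$ does not depend on $A$ \cite{Kr67}. The {\it Poisson suspension} $T_*$ sends a Poisson point process $N$ of intensity $\mu$ to $N\circ T^{-1}$.

\begin{theo}\label{theo2}
Every conservative automorphism $T$ satisfies $\hKr(T)\leq h(T_*)$.
\end{theo}

For probability preserving transformations, positive entropy implies a Lebesgue component in the spectrum. This remains true for Krengel's entropy. For a set $B$ of finite measure, let $\sigma_B$ be the measure on the circle with Fourier coefficients $\mu(B\cap T^{-n}B)$, $n\in\bbZ$.

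\begin{theo}\label{theo3}
If $\hKr(T)>0$, there is a set $B$ of finite measure such that Lebesgue measure is absolutely continuous with respect to $\sigma_B$. In particular, a conservative automorphism with singular spectrum has zero Krengel entropy.
\end{theo}

Our last result concerns Parry's inequality.

\begin{theo}\label{theo4}
For every $h\in(0,\infty)$ there is a conservative ergodic automorphism $T$ of an infinite measure space such that
$$\hPa(T)=0\qquad\text{and}\qquad\hKr(T)=h(T_*)=h.$$
\end{theo}

\noindent{\bf Remark:} With \cite{Pa69} and \cite{JR12}, we conclude that
$$\hPa(T)\leq\hKr(T)\leq h(T_*)$$
always holds and that each inequality can be strict. Theorem \ref{theo4} also shows that Theorem \ref{theo2} cannot be reached through Parry's entropy.

\section{The entropy of a superposition\\ Proof of Theorem \ref{theo1}}
We first prove a counting version of the theorem, and then apply it to many independent copies of the team.

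\subsection{Preliminaries: polynomials that detect the order of the rewards}
Fix $K\geq1$ and a map $\gamma:\{1,\dots,K\}\to\cA$. Let $\cW$ be the set of words $\gamma\circ\pi=\gamma(\pi(1))\cdots\gamma(\pi(K))$, where $\pi$ is a permutation. We say that $z\in\bbR^K$ {\it represents} the point measure $\sum_p\delta_{(z_p,\gamma(p))}$. Two vectors represent the same measure exactly when they differ by a permutation of coordinates that preserves $\gamma$. If the coordinates of $z$ are distinct, the {\it word of $z$} is obtained by reading the letters $\gamma(p)$ in increasing order of $z_p$.

For $u\in\cW$, define
\begin{equation}\label{eq2.1}
\Phi_u(z)=\sum_{\pi:\ \gamma\circ\pi=u}\ \ \prod_{\substack{1\leq i,j\leq K\\ j\geq i+2}}\big(z_{\pi(j)}-z_{\pi(i)}\big)^2 .
\end{equation}
This polynomial has degree at most $K^2$, and its value depends only on the measure represented by $z$. Each summand is the square of the Vandermonde product divided by the differences along a path. Products of this kind are known in physics as Parke--Taylor factors \cite{PT86}.

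\begin{lem}\label{lem2.1}
If $z$ has distinct coordinates and word $u$, then
$$\Phi_u(z)\ \geq\ 14^{-K}\sum_{u'\in\cW}\Phi_{u'}(z)\ >\ 0.$$
\end{lem}
\pf Give each ordering $\pi$ of the points $z_1,\dots,z_K$ the weight
$$\prod_{j=1}^{K-1}\big(z_{\pi(j+1)}-z_{\pi(j)}\big)^{-2},$$
and let $\Sigma(z)$ be the sum of all the weights. The increasing ordering has weight $1/G(z)$, where $G(z)$ is the product of the squared gaps between neighbouring points. With $V(z)=\prod_{i<j}(z_j-z_i)^2$, we have
$$\Phi_u(z)\geq V(z)/G(z),\qquad\sum_{u'}\Phi_{u'}(z)=V(z)\Sigma(z).$$
It therefore suffices to show that $\Sigma(z)G(z)\leq14^{K-1}$. We use induction on $K$, the case $K=1$ being trivial.

Let $g$ be the smallest gap, let $p$ be one of its endpoints, and let $z'$ be obtained by deleting $p$. Every ordering of $z$ arises in a unique way by inserting $p$ into an ordering of $z'$. Inserting $p$ between consecutive terms $x$ and $x'$ multiplies the weight by
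$$\frac{(x-x')^2}{(x-p)^2(x'-p)^2}=\Big(\frac1{x-p}-\frac1{x'-p}\Big)^2\leq\frac2{(x-p)^2}+\frac2{(x'-p)^2}.$$
Inserting it at an end, next to $x$, multiplies the weight by $(x-p)^{-2}$. Each point of $z'$ is adjacent to two places of insertion, and all gaps are at least $g$. Hence
$$\frac{\Sigma(z)}{\Sigma(z')}\leq4\sum_{x\in z'}\frac1{(x-p)^2}\leq\frac8{g^2}\sum_{j\geq1}\frac1{j^2}\leq\frac{14}{g^2}.$$
Deleting $p$ either removes the gap $g$ or adds it to a neighbouring gap, so that $G(z)\leq g^2G(z')$. This completes the induction. $\Box$

\subsection{Counting the superpositions}
Let $n\geq1$. We write $\bF=(F^1,\dots,F^n)$ for an $n$-tuple of teams and $\bs=(s^1,\dots,s^n)$ for their delays. The symbols $W(\bF)$ and $Y(\bF,\bs)$ stand for the $n$-tuples of their words and of their superpositions.

\begin{pr}\label{pr2.1}
Let $\cV$ be a finite set of $n$-tuples of teams such that $W$ maps $\cV$ injectively into $\cW^n$. Let $\cY$ be a finite set of $n$-tuples of point measures. Suppose that, for independent uniform delays in $\{0,\dots,\ell-1\}$,
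\begin{equation}\label{eq2.2}
\bbP\big(Y(\bF,\bs)\in\cY\big)\geq\frac12\qquad\text{for all }\bF\in\cV.
\end{equation}
Then, with $m=\lceil4nK^2/\ell\rceil$,
$$|\cV|\leq4\cdot28^{nK}\,2^m\,|\cY|.$$
\end{pr}

The proof compares two estimates on a determinant, given in Lemmas \ref{lem2.2} and \ref{lem2.3}. We may assume that $\cV$ is not empty. Choose $a$ so that all tracks of index greater than $a$ are empty in all the teams considered, and regard $\bs$ as a variable in $\bbR^{na}$.

For $\bF\in\cV$, number the rewards of each of its teams from $1$ to $K$ so that the $p$-th reward is the letter $\gamma(p)$. The delayed times of these rewards form a vector $z_\bF(\bs)\in(\bbR^K)^n$. It is an affine function of $\bs$, and it represents $Y(\bF,\bs)$. For $\mathbf u\in\cW^n$ and $\mathbf z\in(\bbR^K)^n$, put $\Phi_{\mathbf u}(\mathbf z)=\prod_{j=1}^n\Phi_{u^j}(z^j)$. We consider the square matrix
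$$M(\bs)=\Big(\Phi_{W(\mathbf G)}\big(z_\bF(\bs)\big)\Big)_{\mathbf G,\bF\in\cV},$$
with rows indexed by $\mathbf G$ and columns by $\bF$. Its entries are polynomials in $\bs$ of degree at most $nK^2$.

\begin{lem}\label{lem2.2}
For some $r\geq14^{-nK}|\cV|$, the matrix $M(\bs)$ has an $r\times r$ minor $D(\bs)$ which is not the zero polynomial.
\end{lem}
\pf Delay the $i$-th user of every team by $iR$, and call this choice $\bs^0$. When $R$ is large, the users of each team act one after the other. Then, for every $\bF\in\cV$, each of the $n$ components of $z_\bF(\bs^0)$ has distinct coordinates, and the words of these components form $W(\bF)$.

Divide the column $\bF$ of $M(\bs^0)$ by $\sum_{\mathbf u\in\cW^n}\Phi_{\mathbf u}(z_\bF(\bs^0))$. The new matrix has nonnegative entries. Its column sums are at most $1$, because $W$ is injective on $\cV$. Its eigenvalues thus have modulus at most $1$, and its rank is at least its trace. By Lemma \ref{lem2.1}, every diagonal entry is at least $14^{-nK}$. $\Box$

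Fix such a minor $D$. For an integer point $\bs^*$, let $q(\bs^*)$ be the number of columns $\bF$ of this minor for which $Y(\bF,\bs^*)\in\cY$. Let $\mult(D,\bs^*)$ be the lowest degree of a monomial in the polynomial $\mathbf x\mapsto D(\bs^*+\mathbf x)$.

\begin{lem}\label{lem2.3}
With $d=2^{nK+m}|\cY|$, we have $\mult(D,\bs^*)\geq m\,(q(\bs^*)-d)$.
\end{lem}
\pf Let $\Psi:(\bbR^K)^n\to\bbR^r$ be the polynomial map whose coordinates are the $\Phi_{W(\mathbf G)}$, for $\mathbf G$ a row of the minor. For each $\mathbf y\in\cY$ that can be represented, fix a vector $\zeta_{\mathbf y}$ representing it. Let $E\subset\bbR^r$ be spanned by the partial derivatives of $\Psi$ of order less than $m$ at all the points $\zeta_{\mathbf y}$. Then
$$\dim E\leq\binom{nK+m-1}{nK}|\cY|\leq d.$$

Consider a column $\bF$ with $Y(\bF,\bs^*)=\mathbf y\in\cY$. The map $\Psi$ is unchanged by the permutations preserving $\gamma$ in each component. Therefore
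$$\Psi\big(z_\bF(\bs^*+\mathbf x)\big)=\Psi(\zeta_{\mathbf y}+\Lambda_\bF\mathbf x)$$
for some linear map $\Lambda_\bF$. By Taylor's formula this column equals $P_\bF(\mathbf x)+Q_\bF(\mathbf x)$, where $P_\bF$ takes its values in $E$ and $Q_\bF$ contains only monomials of degree at least $m$.

Expand $D(\bs^*+\mathbf x)$ by multilinearity in these $q(\bs^*)$ columns. A term with more than $d$ columns of the form $P_\bF$ vanishes identically. Every other term has at least $q(\bs^*)-d$ columns of the form $Q_\bF$, and the lemma follows. $\Box$

\noindent{\it Proof of Proposition \ref{pr2.1}:}
We use the Schwartz--Zippel lemma with multiplicities \cite{DKSS13}: if $D$ is a nonzero polynomial in $k$ variables over a field and $I$ is a finite subset of the field, then
$$\sum_{\bs\in I^k}\mult(D,\bs)\leq|I|^{k-1}\deg D.$$
Take $I=\{0,\dots,\ell-1\}$ and $k=na$. By (\ref{eq2.2}), the average of $q$ over $I^k$ is at least $r/2$. Averaging Lemma \ref{lem2.3}, we obtain
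$$m\Big(\frac r2-d\Big)\leq\frac{\deg D}\ell\leq\frac{rnK^2}\ell\leq\frac{mr}4 .$$
Thus $r\leq4d$, and Lemma \ref{lem2.2} gives $|\cV|\leq4\cdot14^{nK}d$. $\Box$

\subsection{From counting to entropy}
\noindent{\it Proof of Theorem \ref{theo1}:}
Write $Y=Y(F,s)$ and $W=W(F)$. We have $H(W)<\infty$, since $\cA$ is finite and $K(F)$ is integrable, and we may assume that $H(Y)<\infty$.

Suppose first that the number of occurrences of each letter in $W$ is deterministic. The case of the empty word is trivial, so we may assume that $W$ takes its values in a set $\cW$ as above. Let $(\bF,\bs)$ consist of $n$ independent copies of $(F,s)$, and let $\eta>0$. By the law of large numbers there are sets $\cY_n$ such that
$$|\cY_n|\leq e^{n(H(Y)+\eta)},\qquad\bbP\big(Y(\bF,\bs)\in\cY_n\big)\longrightarrow1 .$$
Call a value of $\bF$ {\it good} if, with this value frozen, the delays put $Y(\bF,\bs)$ in $\cY_n$ with probability at least $1/2$. By Markov's inequality, $\bF$ is good with probability tending to $1$.

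Choose one good value of $\bF$ for each element of $\cW^n$ which is the word of some good value, and let $\cV_n$ be the set of values chosen. Then $\bbP(W(\bF)\in W(\cV_n))\to1$. By the law of large numbers again, $|\cV_n|\geq e^{n(H(W)-\eta)}$ for large $n$. We apply Proposition \ref{pr2.1}, take logarithms, and let $n\to\infty$ and then $\eta\to0$. This gives
\begin{equation}\label{eq2.3}
H(W)\leq H(Y)+K\log28+\frac{4K^2}\ell\log2\leq H(Y)+4K+\frac{3K^2}\ell .
\end{equation}

In general, let $\kappa$ be the vector of letter counts. It is a function of $W$ and also a function of $Y$, so
$$H(W)=H(\kappa)+H(W\mid\kappa),\qquad H(Y)=H(\kappa)+H(Y\mid\kappa).$$
Given $\kappa$, the delays are still independent, uniform and independent of $F$. Applying (\ref{eq2.3}) conditionally on $\kappa$ and averaging proves (\ref{eq1.1}). $\Box$

\section{The Poisson suspension as a random rewards schema\\ Proof of Theorems \ref{theo2} and \ref{theo3}}
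Let $A$ be a set of measure $\alpha\in(0,1]$ and let $\cP=(P_c)_{c\in\cA}$ be a finite measurable partition of $A$. A point $x$ earns the reward $c$ at time $t$ if $T^tx\in P_c$. The rewards earned by the whole Poisson cloud form the stationary process
$$Z_t=\big(N(T^{-t}P_c)\big)_{c\in\cA},\qquad t\in\bbZ.$$
It is a factor of $T_*$ and $H(Z_0)<\infty$. Its entropy rate therefore satisfies
\begin{equation}\label{eq3.1}
h(Z)=\lim_{n\to\infty}\frac1nH(Z_0,\dots,Z_{n-1})\leq h(T_*).
\end{equation}
Both theorems follow from the next estimate.

\begin{pr}\label{pr3.1}
We have $(1+\sqrt\alpha)\,h(Z)\geq\alpha\,h(T_A,\cP)-13\sqrt\alpha$.
\end{pr}

\subsection{The users of a time window}
Fix integers $L,\ell\geq1$. Let $k(x)=\sum_{t=0}^{L-1}1_A(T^tx)$ be the occupation time of $A$, let $X_L=\{k\geq1\}$, and let $b=\mu(X_L)$. The points of $N$ in $X_L$ can be listed as $x_1,\dots,x_a$, where $a$ is Poisson with mean $b$ and, given $a$, the $x_i$ are independent with law $\mu(\cdot\cap X_L)/b$. Let $F_i$ be the track of the rewards earned by $x_i$ at times $0,\dots,L-1$, and let $F_i$ be empty for $i>a$.

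The total number of rewards of this team is $K=\int k\,{\rm d}N$. Since $\int k\,{\rm d}\mu=\alpha L$ and $k\leq L$,
\begin{equation}\label{eq3.2}
\bbE[K]=\alpha L,\qquad\bbE[K^2]=(\alpha L)^2+\int k^2\,{\rm d}\mu\leq2\alpha L^2 .
\end{equation}
The integral of $k^2$ counts the pairs of visits made by a single user. It plays here the part of the number of self-intersections in \cite{DG09}.

Give every point of $N$ an independent delay, uniform on $\{0,\dots,\ell-1\}$, and let $s_i$ be the delay of $x_i$. Lemmas \ref{lem3.1} and \ref{lem3.2} estimate the two entropies that appear in Theorem \ref{theo1}.

\begin{lem}\label{lem3.1}
We have $H(Y(F,s))\leq H(Z_0,\dots,Z_{L+\ell-1})+\alpha(L+\ell)\log2$.
\end{lem}
\pf Move each point $x$ of $N$ to $T^{-j}x$, where $j$ is its delay. Because $T$ preserves $\mu$, the marking and mapping theorems show that the new cloud is Poisson with intensity $\mu$. Its reward process $Z'$ thus has the law of $Z$.

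If $x_i$ earns $c$ at time $t$, then $T^{-s_i}x_i$ earns $c$ at time $t+s_i$. So $Y(F,s)$ is carried by the times $0\leq t<L+\ell$, and its mass at $(t,c)$ is at most $Z'_t(c)$. Given $Z'_0,\dots,Z'_{L+\ell-1}$, the number of its possible values is at most
$$\prod_{t,c}\big(1+Z'_t(c)\big)\leq2^{\sum_{t,c}Z'_t(c)}.$$
The exponent has mean $\alpha(L+\ell)$. $\Box$

\begin{lem}\label{lem3.2}
We have $H(W(F))\geq\alpha L\,\big(h(T_A,\cP)-2\log2\big)$.
\end{lem}
\pf For $x\in X_L$, let $w(x)$ be the word earned at times $0,\dots,L-1$, and let $\nu$ be its law under $\mu(\cdot\cap X_L)/b$. The list $(w(x_1),\dots,w(x_a))$ has entropy at least $bH(\nu)$. Its words are not empty, so it is recovered by cutting $W(F)$ in one of at most $2^K$ ways. Hence
\begin{equation}\label{eq3.3}
H(W(F))\geq bH(\nu)-\alpha L\log2 .
\end{equation}

To bound $H(\nu)$ from below, let $\rho$ be the return time to $A$ and consider on $A\times\{0,\dots,L-1\}$ the automorphism
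$$U(y,t)=\big(T_Ay,\ t+\rho(y)\bmod L\big).$$
It preserves the product of $\mu$ and counting measure, whose total mass is $\alpha L$, and it has $T_A$ as a factor. Call $(y,t)$ {\it initial} if $t$ is the first nonnegative time at which $T^{-t}y$ visits $A$. The map $(y,t)\mapsto T^{-t}y$ is a measure preserving bijection from the initial points onto $X_L$.

Put $\xi(y,t)=w(T^{-t}y)$ if $(y,t)$ is initial, and $\xi(y,t)=*$ otherwise. Under the normalized measure,
$$H(\xi)\leq\log2+\frac b{\alpha L}H(\nu).$$
For any $(y,t)$, let $j\geq0$ be the least integer such that $U^{-j}(y,t)$ is initial. Then $j<L$, and the atom of $\cP$ containing $y$ is given by letter number $j+1$ of the word $\xi(U^{-j}(y,t))$. This atom is thus a function of $\xi,\xi\circ U^{-1},\dots,\xi\circ U^{-(L-1)}$, so that
$$h(T_A,\cP)\leq h(U,\xi)\leq H(\xi).$$
Therefore $bH(\nu)\geq\alpha L(h(T_A,\cP)-\log2)$, and we conclude by (\ref{eq3.3}). $\Box$

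\noindent{\it Proof of Proposition \ref{pr3.1}:}
Take $\ell=\lceil\sqrt\alpha L\rceil$. Theorem \ref{theo1}, equation (\ref{eq3.2}) and the two lemmas give
$$H(Z_0,\dots,Z_{L+\ell-1})+\alpha(L+\ell)\log2\ \geq\ \alpha L\big(h(T_A,\cP)-2\log2\big)-4\alpha L-6\sqrt\alpha L .$$
Divide by $L$ and let $L\to\infty$. The result follows, since $\alpha\leq\sqrt\alpha\leq1$ and $4\log2+10<13$. $\Box$

\subsection{Comparison of the entropies}
\noindent{\it Proof of Theorem \ref{theo2}:}
Let $h^*$ be the supremum of $h(Z)$ over all choices of $A$ and $\cP$. In view of (\ref{eq3.1}), it is enough to prove that
\begin{equation}\label{eq3.4}
\hKr(T)\leq h^*.
\end{equation}
Let $B$ be a set of finite measure with $\mu(B)h(T_B)>0$. Removing the periodic points of $T_B$ does not change this product, so we assume that $T_B$ is aperiodic. By Rokhlin's lemma there are sets $A\subset B$, of arbitrarily small measure $\alpha$, that meet almost every orbit of $T_B$. For such a set, Abramov's formula \cite{Ab59} states that $\alpha h(T_A)=\mu(B)h(T_B)$. Taking the supremum over $\cP$ in Proposition \ref{pr3.1}, we get
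$$(1+\sqrt\alpha)\,h^*\geq\mu(B)h(T_B)-13\sqrt\alpha .$$
Letting $\alpha\to0$ and then taking the supremum over $B$ proves (\ref{eq3.4}). $\Box$

\subsection{The spectrum}
\noindent{\it Proof of Theorem \ref{theo3}:}
Given (\ref{eq3.4}), the argument is the standard one; see \cite{JMRR10} for the link between Poisson entropy and the spectrum. Choose $A$ and $\cP$ such that $h(Z)>0$. The covariance of $Z_0(c)$ and $Z_n(c)$ is $\mu(P_c\cap T^{-n}P_c)$, so the sequence $(Z_t(c))_t$ has spectral measure $\sigma_{P_c}$.

Suppose that, for every $c$, the density of the absolutely continuous part of $\sigma_{P_c}$ vanishes on a set of positive Lebesgue measure. By the Szeg\H{o}--Kolmogorov theorem, each $Z_0(c)$ then lies in the closed linear span of the constants and of the $Z_t(c)$, $t<0$. This gives $h(Z)=H(Z_0\mid Z_t,\,t<0)=0$, a contradiction. So one of these densities is positive almost everywhere, and we take $B=P_c$. $\Box$

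\section{A tower whose waiting times record the past\\ Proof of Theorem \ref{theo4}}
We build a tower over a transformation of entropy $h$, and we store long blocks of the past in the heights of rare columns. Krengel \cite{Kr70} showed that an ergodic transformation without finite invariant measure has finite one-sided generators. Our construction makes {\it every} set of finite positive measure such a generator.

\subsection{Construction}
Let $\sigma$ be a Bernoulli shift of entropy $h$ on $\cE^\bbZ$, with $\cE$ finite and $(\sigma y)_j=y_{j+1}$. Let $\Theta$ be the set of dyadic integers $\theta=\sum_{m\geq0}\theta_m2^m$ whose digits are not eventually constant, equipped with Haar measure. On $\Omega=\cE^\bbZ\times\Theta$, the map
$$S(y,\theta)=(\sigma y,\theta+1)$$
is ergodic and has entropy $h$. Put $v(\theta)=\min\{m:\theta_m=0\}$.

For $m\geq0$, let $J_m=|\cE|^{2^m}$ and fix a bijection $e_m:\cE^{2^m}\to\{1,\dots,J_m\}$. Set $D_0=1$ and $D_{m+1}=10\cdot2^{m+1}J_mD_m$, and define
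$$r(y,\theta)=10\,D_m\,e_m(y_{-2^m+1},\dots,y_0),\qquad\text{where }m=v(\theta).$$
The following properties are immediate.
\begin{itemize}
\item[(i)] If $v(\theta)<n$, then $r(y,\theta)\leq2^{-n}D_n$.
\item[(ii)] If $v(\theta)\geq n$, then $r(y,\theta)$ is a positive multiple of $10D_n$.
\item[(iii)] The value $r(y,\theta)$ determines $m=v(\theta)$ and $(y_{-2^m+1},\dots,y_0)$.
\end{itemize}

Let $X=\{(\omega,j):\omega\in\Omega,\ 0\leq j<r(\omega)\}$, and let $\mu$ be the restriction to $X$ of the product of the probability on $\Omega$ and counting measure. The tower map $T$ sends $(\omega,j)$ to $(\omega,j+1)$ if $j+1<r(\omega)$, and to $(S\omega,0)$ otherwise. It is conservative and ergodic. Since $D_m\geq2^m$, the measure $\mu$ is infinite. The map induced on the base is $S$, so $\hKr(T)=h$.

An {\it $n$-block} is a run of $2^n$ consecutive points of an orbit of $S$, starting at a point with $\theta\equiv0\bmod2^n$. Its last point has $v\geq n$ and the others have $v<n$. By (i),\begin{equation}\label{eq4.1}
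T\text{ crosses all the columns of an $n$-block but the last in at most $D_n$ steps.}
\end{equation}

\subsection{Parry's entropy}
\begin{pr}\label{pr4.1}
If $0<\mu(B)<\infty$, the map $x\mapsto(1_B(T^tx))_{t\geq1}$ is injective on a Borel set of full measure.
\end{pr}
\pf Let $f(\omega)$ be the number of points of $B$ in the column over $\omega$. Its integral is $\mu(B)$. By Birkhoff's theorem we may restrict ourselves to the points $x=(\omega,j)$ for which
\begin{equation}\label{eq4.2}
\sum_{i=0}^{k-1}f(S^i\omega)=\mu(B)k+o(k),\qquad k\to\infty.
\end{equation}
Write $\omega=(y,\theta)$ and take $n>v(\theta)$. The last point of the $n$-block of $\omega$ is $S^{i_n}\omega$, where
$$i_n=2^n-1-(\theta\bmod2^n).$$
Let $\tau_n$ be the time at which the orbit of $x$ enters the column over this point, and let $\rho_n=r(S^{i_n}\omega)$. By (\ref{eq4.1}) and (ii), $0<\tau_n\leq D_n$ and $\rho_n$ is a positive multiple of $10D_n$. Equations (\ref{eq4.1}) and (\ref{eq4.2}) show that the orbit of $x$ visits $B$
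\begin{itemize}
\item[(a)] $o(2^n)$ times during $[\tau_n,\tau_n+\rho_n)$, which it spends in a single column;
\item[(b)] at least $\mu(B)2^n-o(2^n)$ times during $[\tau_n+\rho_n,\tau_n+\rho_n+D_n]$, in which it crosses all the columns of the next $n$-block but the last.
\end{itemize}

Let $x'$ be a second such point, with the same visits to $B$ at positive times, and use primes for the quantities attached to it. If $\rho_n<\rho'_n$, then $\rho_n+10D_n\leq\rho'_n$. The interval in (b) for $x$ is then contained in the interval in (a) for $x'$, which is impossible for large $n$. By symmetry, $\rho_n=\rho'_n$ for all large $n$.

We have $v(\theta+i_n)=n$ if and only if $\theta_n=0$. By (iii), it follows that $\theta_n=\theta'_n$ for large $n$. Thus $\theta'=\theta+u$ for some $u\in\bbZ$, and $i'_n=i_n-u$ for large $n$. Using (iii) again, we get
$$y_j=y'_{j-u}\qquad\text{for }i_n-2^n<j\leq i_n .$$
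These intervals exhaust $\bbZ$, because $\theta$ has infinitely many digits of each kind. Hence $\omega'=S^u\omega$, and $x'=T^tx$ for some $t\in\bbZ$.

If $t\neq0$, the sequence $(1_B(T^kx))_{k\geq1}$ is eventually periodic, and it contains infinitely many ones by (b). This contradicts (a), as $\rho_n\geq2^n$. So $x'=x$. $\Box$

Let $\cC$ be a sub-$\sigma$-field on which $\mu$ is $\sigma$-finite and such that $T^{-1}\cC\subset\cC$. It contains a set $B$ with $0<\mu(B)<\infty$, and $T^{-1}\cC$ contains all the sets $T^{-t}B$, $t\geq1$. An injective Borel map between standard Borel spaces generates the Borel $\sigma$-field of its domain (Lusin--Souslin). By Proposition \ref{pr4.1}, we therefore have $T^{-1}\cC=\cC=\cB$ modulo $\mu$. This proves that $\hPa(T)=0$.

\subsection{The Poisson entropy}
Theorem \ref{theo2} gives $h(T_*)\geq h$, and it remains to prove the reverse inequality. For $w\in\cE^{2^n}$, let
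$$E_w=\big\{((y,\theta),0):\ \theta\equiv0\bmod2^n,\ (y_0,\dots,y_{2^n-1})=w\big\},$$
and let $\mathcal F_n$ be the factor of $T_*$ generated by the counts $N(T^tE_w)$, for $t\in\bbZ$ and $w\in\cE^{2^n}$.

The heights of all the columns of an $n$-block but the last depend only on the letters of the block. Consequently each $E_w$ is a finite disjoint union of translates of sets $E_{w'}$ with $w'\in\cE^{2^{n+1}}$, and $\mathcal F_n\subset\mathcal F_{n+1}$. For the same reason, if $C$ is a cylinder of $\Omega$ and $j\geq0$, the set $(C\times\{j\})\cap X$ is a finite disjoint union of sets $T^tE_w$, up to a set whose measure tends to $0$ as $n\to\infty$. Indeed, the only base points that are lost lie within a bounded distance of the ends of their $n$-block. The $\mathcal F_n$ therefore generate the whole $\sigma$-field of the suspension, and $h(T_*)$ is the limit of their entropies.

The vector $(N(E_w))_w$ is determined by a Poisson variable $\Pi_n$ of mean $2^{-n}$ together with $\Pi_n$ independent words, each of entropy $2^nh$. Hence the entropy of $\mathcal F_n$ is at most $H(\Pi_n)+h$, which tends to $h$. This completes the proof of Theorem \ref{theo4}. $\Box$

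\end{document}
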